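# Entanglement of trapped Fermi gases beyond the leading logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first two terms, of order $N^{(d-1)/d}\ln N$ and $N^{(d-1)/d}$, in the ground-state entanglement entropies of $N$ noninteracting fermions in a smooth trap. The result holds in any dimension $d$, for every Rényi index $0<\alpha<\infty$, and for regions with a general piecewise smooth boundary. The second term is nonlocal, and is given explicitly by the classical trajectories at the Fermi energy. It requires a condition on periodic orbits, which every harmonic trap with filled shells satisfies. The nonlocal part cancels in the difference $S_A-\pi^2V_A/3$ between the von Neumann entropy and the rescaled particle variance. This difference obeys a strict area law with a universal coefficient, which proves and extends a conjecture of Smith, Le Doussal, Majumdar and Schehr.

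## I. Introduction

Cold atomic gases are held in smooth traps, so that their density varies across the sample [1]. For noninteracting fermions, the entanglement of a region $A$ is fixed by the statistics of the number of particles in $A$ [2,3]. In a homogeneous gas, both the entropy $S_A$ and the particle variance $V_A$ grow as $N^{(d-1)/d}\ln N$ [4,5].

Vicari [6] found the same growth in harmonic traps, by reducing half-spaces and stripes to one-dimensional (1D) problems. He argued that $S_A/V_A=\pi^2/3+O(1/\ln N)$ for any region. The leading behavior has since been established for general potentials and smooth regions strictly inside the cloud. Deleporte and Lambert [7] obtained it for the variance. Ma and Zheng [8] obtained it for the entropies and a large class of other spectral functions. Their error is $o(N^{(d-1)/d}\ln N)$, and they list a remainder of order $N^{(d-1)/d}$ as an open question.

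The next term matters because it is smaller only by a logarithm. It has been computed for 1D systems by Fisher–Hartwig, random-matrix and conformal methods [6,9–11]. Smith *et al.* [12] derived it for the variance by a WKB calculation, for intervals in 1D and for centered balls in central potentials. They conjectured the corresponding formula for the entropies. These results for traps all rely on a reduction to one dimension.

In this paper we compute the second term without any symmetry of the trap or of the region, and we prove the resulting formula. For $d\ge2$ the boundary may have corners and may cross the edge of the cloud, as that of a half-space does.

The guiding idea is that a Fermi surface is a family of chiral 1D fermions [13]. We attach one to each classical orbit, and use the solvability of a chiral fermion on several intervals [14]. We work with a local density of entropy, a variant of the entanglement contour of Ref. [15], which was compared with the density of fluctuations in Ref. [16]. The main new step is to show that the chiral description holds at each distance from the boundary, with errors that are summable over all length scales.

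Section II defines the observables. Section III states the general result and derives it from five lemmas, which are proved in the appendices. Sections IV and V apply it in one and higher dimensions, and Sec. VI contains our conclusions.

## II. Ground state and observables

### A. The trapped gas

The one-particle Hamiltonian is $H=-\hbar^2\Delta/2+V(x)$ on $\mathbb R^d$. We assume that $V$ is smooth and tends to $+\infty$ at infinity, and that $V$ and each of its derivatives grow at most polynomially. We fix $\mu>\min V$ such that $\nabla V\ne0$ wherever $V=\mu$. The local Fermi momentum is $p_F(x)=\sqrt{2(\mu-V(x))_+}$.

The ground state fills the range of the projector $P=1(H\le\mu_\hbar)$, where $\mu_\hbar=\mu+O(\hbar)$. We let $\hbar\to0$, possibly along a sequence, so that $N\propto\hbar^{-d}$. In a harmonic trap this is the limit $N\to\infty$ at $\hbar=1$, with the region dilated together with the cloud.

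The region $A$ is open, possibly unbounded, and has a Lipschitz, piecewise $C^2$ boundary. Polyhedra are allowed. We assume that $\partial A$ meets the cloud $\{V<\mu\}$. For $d=1$ we also assume $V\neq\mu$ on $\partial A$.

### B. Entropies and particle fluctuations

Let $Q$ be multiplication by $1_A$. The overlap matrix is $\mathbb A=PQP$, and our observables have the form $\operatorname{Tr}f(\mathbb A)$ [3]. The variance $V_A$ corresponds to $f=\lambda(1-\lambda)$. The Rényi entropy $S_A^{(\alpha)}$ corresponds to
$$s_\alpha(\lambda)=\frac{\ln[\lambda^\alpha+(1-\lambda)^\alpha]}{1-\alpha},$$
and $\alpha\to1$ gives the von Neumann entropy $S_A$.

Set $\lambda(w)=(1+e^{2\pi w})^{-1}$. We call a continuous $f$ *admissible* if $f(\lambda)=f(1-\lambda)$ and $f(\lambda(w))$ is analytic and exponentially decaying in some strip $|{\rm Im}\,w|\le w_0<1/4$. All the $s_\alpha$ are admissible, as are the polynomials giving the even cumulants. With $\Psi$ the digamma function, define
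$$U(f)=2\pi\!\int\! f(\lambda(w))\,dw=2\!\int_0^1\!\frac{f(\lambda)}{\lambda}d\lambda,\qquad Y(f)=-2\pi\!\int\! f(\lambda(w))\,{\rm Re}\,\Psi(\tfrac12+iw)\,dw .$$

To evaluate them, use
$$-{\rm Re}\,\Psi(\tfrac12+iw)=\int_0^\infty\Big(\frac{\cos2wt}{\sinh t}-\frac{e^{-2t}}t\Big)dt$$
and the Fourier transform of $\cosh^{-2}\pi w$. For the variance this gives $U=1$ and $Y=1+\gamma_E$. For $s_\alpha$ it gives $U=2\pi^2C_\alpha$ and $Y=Uy_\alpha$, with the known constants [6,9]
$$C_\alpha=\frac{1+\alpha^{-1}}{12},\qquad y_\alpha=\int_0^\infty\frac{dt}t\Big[\frac6{1-\alpha^{-2}}\Big(\frac1{\alpha\sinh(t/\alpha)}-\frac1{\sinh t}\Big)\frac1{\sinh t}-e^{-2t}\Big].$$

### C. Classical motion at the Fermi energy

Let $z=(x,p)$ and $e(z)=p^2/2+V(x)$, and let $z(t)$ be the classical trajectory starting at $z$. The Fermi surface $\Sigma=\{e=\mu\}$ carries the invariant measure $d\mathcal L=\delta(e-\mu)\,dz$.

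The flux through $\partial A$ is $d\Phi=|p_\perp|\,\delta(e-\mu)\,dS\,dp$, where $p_\perp$ is the normal momentum. Its total mass $\Phi$ determines the number of transverse channels,
$$\mathcal N=\frac{\Phi}{2(2\pi\hbar)^{d-1}}=\frac{v_{d-1}}{(2\pi\hbar)^{d-1}}\int_{\partial A}p_F^{d-1}\,dS,$$
where $v_{d-1}$ is the volume of the unit ball in $\mathbb R^{d-1}$. Thus $\mathcal N\propto N^{(d-1)/d}$. Finally, set
$$D(t)=\mathcal L\{z:\ 1_A(x(t))\ne1_A(x)\},$$
$$\Lambda=\frac1\Phi\int\ln\frac{2p_\perp^2}{\hbar}\,d\Phi-1+\int_0^\infty\Big[\frac{D(t)}\Phi-t\,1_{t<1}\Big]\frac{dt}{t^2}.\tag{1}$$
Both integrals converge (App. C).

The second term requires one of the following conditions.

**(NP)** The periodic orbits in $\Sigma$ have zero measure. This is the usual condition for two-term Weyl laws [17].

**(CS)** Almost all orbits in $\Sigma$ have the same minimal period $\tau$. Moreover, in every bounded interval the spectrum of $(\mu_\hbar-H)/\hbar$ lies within $o(1)$ of $(2\pi/\tau)(\mathbb Z+\frac12)$.

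A harmonic trap satisfies (NP) if some ratio of its frequencies is irrational. Otherwise its closed shells satisfy (CS).

## III. Two-term asymptotic behavior

### A. The general result

**Theorem.** *For every admissible $f$,*
$$\operatorname{Tr}f(\mathbb A)=\frac{\mathcal N}{2\pi^2}\Big[U(f)\ln\frac1\hbar+O(1)\Big].\tag{2}$$
*If (NP) or (CS) holds, then*
$$\operatorname{Tr}f(\mathbb A)=\frac{\mathcal N}{2\pi^2}\big[U(f)\Lambda+Y(f)+o(1)\big].\tag{3}$$

In particular, under either condition,
$$S_A^{(\alpha)}=C_\alpha\mathcal N\,[\Lambda+y_\alpha+o(1)],\qquad V_A=\frac{\mathcal N}{2\pi^2}[\Lambda+1+\gamma_E+o(1)].\tag{4}$$
Eliminating $\Lambda$ gives a strict area law,
$$S_A^{(\alpha)}-\frac{\pi^2}6(1+\alpha^{-1})V_A=C_\alpha\mathcal N\,[y_\alpha-1-\gamma_E+o(1)].\tag{5}$$

For the cumulant of order $2n\ge4$, the function $f$ is $(2\pi)^{2-2n}\partial_w^{2n-2}[\lambda(1-\lambda)]$. Hence $U(f)=0$, and these cumulants also obey strict area laws. For example,
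$$V_A^{(4)}/\mathcal N\to-\frac{3\zeta(3)}{4\pi^4}=-0.009255\ldots,$$
which agrees with the 1D value quoted in Ref. [6].

### B. Derivation from local estimates

Let $\nu_x$ be the spectral measure of $\mathbb A$ in the vector $P(\cdot,x)$. Then
$$\operatorname{Tr}f(\mathbb A)=\int\rho_f(x)\,dx,\qquad\rho_f(x)=\int f\,d\nu_x .$$
By Agmon's estimate, the exterior of any neighborhood of the cloud contributes $O(\hbar^\infty)$. We therefore work in a fixed large ball, and include a fixed smooth cutoff in all the weights below.

Let $J_z$ be the set of real times at which $x(t)$ and $x$ lie on opposite sides of $\partial A$. We shall compare $\rho_f$ with $U(f)\,m/2$, where
$$m(x)=\frac{(2\pi\hbar)^{1-d}}{4\pi^2}\int dp\,\delta(e-\mu)\int_{J_z}\frac{dt}{t^2}.$$

Let $R(x)=\min\{1,{\rm dist}(x,\partial A)\}$. The shell $\mathcal S_r=\{x\notin A:\ r/8\le R(x)\le8r\}$ has volume $O(r)$, and $\int_{\mathcal S_r}m\,dx\le C\hbar^{1-d}$. Lemmas 1–3 concern points outside $A$. Exchanging $A$ with its complement sends $\lambda$ to $1-\lambda$, and gives the corresponding statements inside.

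**Lemma 1.** *For $q>0$ and $\hbar\le r\le1$,*
$$\int_{\mathcal S_r}dx\int\lambda^q\,d\nu_x\le C_q\hbar^{1-d}.$$

This is a local counterpart of the Schatten bounds of Ref. [8].

**Lemma 2.** *Let $\hbar\le r\le1$, and let $0\le\omega\le1$ be supported in $\mathcal S_r$ with $|\nabla\omega|\le C/r$. Then, for some $c>0$ depending on $f$,*
$$\Big|\int\omega\,\big[\rho_f-\tfrac12U(f)m\big]dx\Big|\le C\hbar^{1-d}\big[r^c+(\hbar/r)^c\big].$$

**Lemma 3.** *Assume (NP) or (CS). If $\omega\ge0$ is a fixed Lipschitz function supported at positive distance from $A$, the same integral is $o(\hbar^{1-d})$.*

Let $\chi(u)$ equal 1 for $u\le1/2$ and 0 for $u\ge2$, and be linear in $\ln u$ in between.

**Lemma 4.** *As $\varrho\to0$,*
$$\frac12\int[1-\chi(R/\varrho)]\,m\,dx=\frac{\mathcal N}{2\pi^2}\Big[\Lambda-\frac1\Phi\int\ln\frac{2\varrho|p_\perp|}\hbar\,d\Phi+o(1)\Big].$$

**Lemma 5.** *If first $\hbar\to0$ and then $K\to\infty$,*
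$$\int\chi(R/K\hbar)\,\rho_f\,dx=\frac{\mathcal N}{2\pi^2}\Big[\frac{U(f)}\Phi\int\ln(2K|p_\perp|)\,d\Phi+Y(f)+o(1)\Big].$$

*Proof of the theorem.* For $K\ge2$ and $r_0\le1/4$, write
$$1=\chi(R/K\hbar)+[\chi(R/r_0)-\chi(R/K\hbar)]+[1-\chi(R/r_0)].$$
On each side of $\partial A$, the middle term is a sum of weights of the kind in Lemma 2, with $r=2^jK\hbar\le r_0$. Replacing $\rho_f$ by $U(f)m/2$ there costs two geometric series, with sum at most $C\hbar^{1-d}(K^{-c}+r_0^c)$. By Lemma 3, the same replacement in the last term costs $o(\hbar^{1-d})$.

Now add Lemma 4, with $\varrho=K\hbar$, to Lemma 5. The logarithms containing $K$ cancel. Letting $\hbar\to0$, and then $K\to\infty$ and $r_0\to0$, gives Eq. (3).

For Eq. (2), keep $K$ and $r_0$ fixed. Bound the last term by Lemma 1, and the first by $P(x,x)\le C\hbar^{-d}$ (App. C). ∎

## IV. One-dimensional traps

Let the cloud be a single interval, and let $\tau$ be the period at energy $\mu$. By the Bohr–Sommerfeld rule, the levels near $\mu$ have spacing $2\pi\hbar/\tau+o(\hbar)$. Placing $\mu_\hbar$ midway between two of them gives (CS). Define
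$$c_\tau(t)=\frac\tau\pi\sin\frac{\pi t}\tau,\qquad\text{so that}\quad c_\tau(t)^{-2}=\sum_{n\in\mathbb Z}(t+n\tau)^{-2}=-\partial_t^2\ln|c_\tau(t)| .\tag{6}$$

Suppose that $A$ has endpoints $x_1,\dots,x_n$ inside the cloud, which the orbit passes at times $t_1<\dots<t_{2n}$ during one period. Then $\mathcal N=n$. Integrating Eq. (1) with the help of Eq. (6), we obtain
$$S_A^{(\alpha)}=C_\alpha\Big[\sum_{i=1}^n\Big(\ln\frac{2p_F(x_i)^2}\hbar+y_\alpha\Big)-\sum_{i<j}(-1)^{i-j}\ln c_\tau(t_j-t_i)\Big]+o(1).$$
For one interval, this proves the 1D conjecture of Ref. [12].

As a check, take $V=x^2/2$, $\hbar=1$ and $A=[-x,x]$, with $\zeta=x/\sqrt N\in(0,\sqrt2)$. Then
$$S_A^{(\alpha)}=2C_\alpha\big\{\ln[2N\zeta(2-\zeta^2)^{3/2}]+y_\alpha\big\}+o(1).$$
This is the scaling function approximated numerically in Ref. [6] and obtained in Ref. [10].

## V. Traps in higher dimensions

### A. Central potentials

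For a centered ball of radius $r$, one has $\mathcal N=2(p_F(r)\,r/\hbar)^{d-1}/\Gamma(d)$. Equation (5) is then the conjecture of Ref. [12]. It therefore holds for every central potential of Sec. II that satisfies (NP) or (CS).

### B. Half-spaces in harmonic traps

Take $V=\sum_i\Omega_i^2x_i^2/2$, $\hbar=1$ and $\mu\to\infty$. Let $A=\{n\cdot x>0\}$ for an arbitrary unit vector $n$. Unless $n$ is a principal direction, the problem does not separate.

In the variables $(\Omega_ix_i,p_i)$, the measure $\mathcal L$ is uniform on a sphere, and $n\cdot x(t)$ is a linear form. Two linear forms have opposite signs with probability equal to their angle divided by $\pi$. Hence
$$\frac{D(t)}\Phi=\frac1{\bar\Omega}\arccos\Big(\bar\Omega^2\sum_i\frac{n_i^2}{\Omega_i^2}\cos\Omega_it\Big),\qquad\bar\Omega^{-2}=\sum_i\frac{n_i^2}{\Omega_i^2}.$$
Under $d\Phi$, the variable $u=1-p_\perp^2/2\mu$ has density proportional to $u^{d-2}$. With $H_n=\sum_{j\le n}1/j$, this gives
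$$\mathcal N=\frac{\bar\Omega\,\mu^{d-1}}{(d-1)!\prod_i\Omega_i},\qquad\frac1\Phi\int\ln(2p_\perp^2)\,d\Phi=\ln4\mu-H_{d-1}.$$
Equation (4) is thus reduced to a single time integral.

In the isotropic trap, $\Omega_i=1$, we have $D/\Phi=\|t\|$, the distance from $t$ to $2\pi\mathbb Z$. The time integral in Eq. (1) equals $1+\ln2$. For closed shells, with $\mu=(d!\,N)^{1/d}$,
$$S_{\rm HS}^{(\alpha)}=C_\alpha\frac{\mu^{d-1}}{(d-1)!}\big[\ln8\mu-H_{d-1}+y_\alpha+o(1)\big].$$

For $d=1,2$ this reproduces both terms found in Ref. [6]. The leading von Neumann coefficient is $c_l=(d!)^{-1/d}/6$. For $d=3$ it equals $6^{-4/3}$, which corrects the value $6^{-3/2}$ printed there.

### C. A quadrant

Consider $A=\{x_1>0,\ x_2>0\}$ in the isotropic 2D trap. Its boundary consists of two radial half-lines, so the flux integrals are those of a half-plane. The phases of the two oscillators are independent and uniform, which gives $D/\Phi=\|t\|-\|t\|^2/2\pi$. Since $\int_0^\infty\|t\|^2t^{-2}dt=2\pi\ln2$, closed shells satisfy
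$$S_{\rm quadrant}^{(\alpha)}=S_{\rm HS}^{(\alpha)}-C_\alpha\sqrt{2N}\,\ln2+o(\sqrt N).$$
The second term therefore cannot be an integral of local data along the boundary.

## VI. Conclusions

We have obtained the following results for trapped noninteracting fermions in any dimension.

(i) The leading logarithmic law has a remainder $O(N^{(d-1)/d})$, with no assumption on the classical motion. In a harmonic trap this also covers Slater determinants with a partly filled shell. Indeed, completing the shell adds $O(\mathcal N)$ rows and columns to $\mathbb A$, which changes $\operatorname{Tr}f(\mathbb A)$ by $O(\mathcal N)$ because the eigenvalues interlace. Thus $S_A/V_A=\pi^2/3+O(1/\ln N)$, as anticipated in Ref. [6].

(ii) Under (NP) or (CS), the next term is given by Eqs. (1) and (3). Its nonlocal part is the same for the variance and all the entropies, up to the factor $U(f)$.

(iii) Under the same conditions, the variance and the density on $\partial A$ determine each entropy up to $o(N^{(d-1)/d})$, through Eq. (5).

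We have not obtained a rate for the $o(1)$ in Eq. (3), nor the second term for partly filled shells.

## Appendix A: Two solvable problems

### 1. A chiral fermion

Let $\mathcal K$ be either $L^2(\mathbb R,dt)$, in which case we set $\tau=\infty$ and $c_\infty(t)=t$, or the space of $\tau$-antiperiodic functions with the norm of $L^2(0,\tau)$. We write $\hat\psi(E)=\int\psi(t)e^{iEt}dt$. The projector $\Pi$ onto $E>0$ has kernel $1/[2\pi i\,c_\tau(t-s-i0)]$. Its range is the Hardy space of the lower half-plane.

Let $J\subset\mathbb R$ be measurable, at positive distance from $0$, and $\tau$-periodic if $\tau<\infty$. Set
$$\psi_0=\frac{1_J}{2\pi i\,c_\tau},\qquad\|\psi_0\|^2=\frac1{4\pi^2}\int_J\frac{dt}{t^2}.$$
For real $\beta$ and $a=1-e^{-\beta}$, we solve $\psi_\beta=\psi_0+a1_J\Pi\psi_\beta$ by the classical Riemann–Hilbert method [14,18]. Define
$$X(\zeta)=\exp\Big[\frac\beta{2\pi i}\int_J\Big(\frac1{\zeta-s}+\frac1s\Big)ds\Big].$$
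Then $X(0)=1$ and $|X|\le e^{|\beta|/2}$, and $X$ is periodic when $J$ is. Its boundary values $X_\pm(t)=X(t\pm i0)$ satisfy $X_--X_+=a1_JX_-$.

The function $(X-1)/(2\pi i\,c_\tau)$ belongs to the Hardy space of each half-plane. Its jump across the real axis is $a\psi_0X_-$. Therefore
$$\psi_\beta=\psi_0X_-,\qquad a\,\Pi\psi_\beta=\frac{X_--1}{2\pi i\,c_\tau}\tag{A1}$$
solves the equation. Since $\langle\psi_0,\psi_\beta\rangle=(\Pi\psi_\beta)(0)=X'(0)/2\pi ia$, we get
$$\langle\psi_0,\psi_\beta\rangle=\frac\beta a\|\psi_0\|^2=\|\psi_0\|^2\int_0^1\frac{d\lambda}{1-a\lambda}.\tag{A2}$$
Thus, for every $J$, the spectral measure of $1_J\Pi1_J$ in $\psi_0$ is uniform on $[0,1]$.

### 2. A half-line in the homogeneous gas

Let $\mathbb A_1=P_1Q_1P_1$ on $L^2(\mathbb R)$, with $\hbar=1$, $P_1=1(|p|\le1)$ and $Q_1=1(x>0)$. In momentum space its kernel is $1/[2\pi i(k-k'-i0)]$ on $(-1,1)$.

The unitary substitution $k=\tanh(\xi/2)$ turns $\mathbb A_1$ into convolution with $1/[4\pi i\sinh((s-i0)/2)]$, whose symbol is $\lambda(w)$. Hence $f(\mathbb A_1)$ is convolution with
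$$\check f(s)=\frac1{2\pi}\int f(\lambda(w))e^{iws}dw .$$
With $s=\xi-\xi'$ and $Z=(\xi+\xi')/2$, one has $k-k'=2\sinh(s/2)/[\cosh Z+\cosh(s/2)]$.

For $0<\kappa<1$, the momentum kernel of $|x|^{-\kappa}$ is $\pi^{-1}\Gamma(1-\kappa)\sin(\pi\kappa/2)\,|k-k'|^{\kappa-1}$. It follows that
$$\int|x|^{-\kappa}f(\mathbb A_1)(x,x)\,dx=\frac{\Gamma(1-\kappa)}\pi\sin\frac{\pi\kappa}2\iint\frac{|2\sinh(s/2)|^{\kappa-1}\check f(s)}{[\cosh Z+\cosh(s/2)]^\kappa}\,dZ\,ds .$$
The $Z$ integral is $2^{1+\kappa}/\kappa+O(\kappa(1+s^2))$. The $s$ integral follows from
$$\int|2\sinh(s/2)|^{\kappa-1}e^{iws}ds=2\,{\rm Re}\,B\big(\kappa,\tfrac{1-\kappa}2-iw\big).$$
Expanding the beta function at small $\kappa$ gives
$$\int|x|^{-\kappa}f(\mathbb A_1)(x,x)\,dx=\frac1{2\pi^2}\Big[\frac{U(f)}\kappa+U(f)\ln2+Y(f)\Big]+O(\kappa).\tag{A3}$$

## Appendix B: Wave packets and the local entanglement spectrum

Below, $C$ and $c$ are positive constants, $k$ is an arbitrarily large exponent, and $\langle s\rangle=(1+s^2)^{1/2}$. The point $x$ lies outside $A$, so that $J=J_z=\{t:x(t)\in A\}$.

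### 1. Basic estimates

Choose a length $\ell\in[\hbar,1]$ and set $h=\hbar/\ell$. Let
$$u=u_z,\qquad u_z(y)=(\pi\hbar\ell)^{-d/4}\exp\big(ip\cdot y/\hbar-|y-x|^2/2\hbar\ell\big),$$
and let $\nu_z$ be the spectral measure of $\mathbb A$ in $Pu_z$. Integration over $p$ gives
$$\int\tilde\omega(x)\,\nu_x\,dx=\int\frac{dz}{(2\pi\hbar)^d}\,\omega(x)\,\nu_z,\tag{B1}$$
where $\tilde\omega$ is $\omega$ convolved with a normalized Gaussian of width $\sqrt{\hbar\ell}$.

For large $|p|$, the bound $\|(H-e(z))^ku\|\le C(\sqrt h\,|p|)^k$ implies $\|Pu\|\le C(\sqrt h/|p|)^k$. We may therefore restrict $z$ to a fixed compact set.

When we follow one packet, we measure lengths and times in units of $\ell$. The volume element $dz$ stays in the original units. The Planck constant becomes $h$, and the potential becomes $V(x+\ell y)$. Set $G=(\mu_\hbar-H)/h$, so that $P=1(G\ge0)$.

We use the propagation theorem for coherent states [19,20]. *For bounded times and every $k$, the vector $e^{itG}u$ equals, up to $O(h^k)$ in norm, a packet of width $\sqrt h$ centered at $z(t)$, whose profile stays in a bounded subset of Schwartz space.* It is proved by Taylor expansion and Duhamel's formula, and its constants depend only on polynomial bounds for derivatives of the potential. These bounds are uniform in $x$ and $\ell$. In particular,
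$$\|(Q-1_J(t))e^{itG}u\|=O(h^\infty)\quad\text{if }{\rm dist}(x(t),\partial A)\ge h^{0.45}.\tag{B2}$$

*Energy distribution.* In the scaled units, define
$$g=|\nabla e(z)|+\sqrt h,\qquad b=\sqrt h/g\le1,\qquad\eta=\frac{\mu_\hbar-e(z)}{g\sqrt h}.$$
The Hessian of $e$ is bounded, so $|z(t)-z|\ge|t||\nabla e(z)|/2$ for $|t|\le t_0$, with a fixed $t_0\le1$. The operator $bG-\eta=-(H-e(z))/g\sqrt h$ preserves bounded Schwartz profiles centered at $z$. Packets with distant centers have rapidly decaying overlaps. Hence, for $|t|\le t_0$,
$$\mathcal C(t)\equiv\langle u,e^{itG}u\rangle=e^{i\eta t/b}\varphi(t/b),\qquad|\varphi^{(j)}(s)|\le C_{jk}\langle s\rangle^{-k}.\tag{B3}$$

Let $\sigma_z$ be the spectral measure of $G$ in $u$. Multiply Eq. (B3) by a cutoff whose Fourier transform is nonnegative, and positive on $[0,1]$. Taking the Fourier transform gives
$$\sigma_z([E,E+1])\le Cb\,\langle bE-\eta\rangle^{-k}.\tag{B4}$$

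Fix an even $\theta\in C_c^\infty(-t_0/2,t_0/2)$ equal to 1 near 0. Replacing $H$ by its linearization at $z$, Duhamel's formula gives $\varphi(s)=e^{-s^2/4}+O(b\langle s\rangle^C)$. Combined with the decay in Eq. (B3), this yields
$$n_z\equiv\int\theta\,\mathcal C\,dt=2\sqrt\pi\,b\,\big[e^{-\eta^2}+O(\sqrt b)\big].\tag{B5}$$

*Integration over a shell.* For $r\le\ell$ and $|hE|\le c$,
$$\int_{x\in\mathcal S_r}b\,\langle bE-\eta\rangle^{-k}dz\le Chr.\tag{B6}$$

For $d\ge2$, fix $x$ and use $s=p^2/2$ as the radial variable, which has bounded Jacobian. The width $\gamma(s)=g\sqrt h$ satisfies $\gamma\ge h$ and $|\gamma(s)-\gamma(s')|\le\sqrt{2h|s-s'|}$. Let $s_0\ge0$ minimize $|e-\mu_\hbar+hE|$. These inequalities bound $\gamma(s)/\gamma(s_0)$ and its inverse by $C\langle bE-\eta\rangle$. The integrand is therefore at most $Ch\,\gamma(s_0)^{-1}\langle(s-s_0)/\gamma(s_0)\rangle^{-2}$, whose integral is $O(h)$.

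For $d=1$, only energies near $\mu$ matter. If $r$ is small, then $|p|\ge c$ there, and we integrate over $p$. Otherwise $\ell\ge c$ and $g\ge c$, and we use $e$ as a coordinate in phase space.

Equations (B4) and (B6) imply
$$\int_{x\in\mathcal S_r}\sigma_z([-E,E])\,dz\le ChrE\qquad(E\ge1),\tag{B7}$$
the case $hE>c$ being trivial.

*The vector $v=QPu$.* Suppose that $x$ is at scaled distance at least $\varepsilon/8$ from $A$, with $h^{0.01}\le\varepsilon\le1$. The trajectory keeps half this distance for $|t|\le t_1=c\min(1,\varepsilon/g)$.

In $Pu=\int e^{itG}u\,dt/[2\pi i(t-i0)]$, insert the cutoff $\theta(t/t_1)$. By Eq. (B2), $Q$ maps this part to $O(h^\infty)$. The singularity at $t=0$ is harmless, because Eq. (B2) and $\|Gu\|\le C/h$ give $\|Q(e^{itG}-1)u\|=|t|^{1/2}O(h^\infty)$. Thus
$$v=QF(G)u+O(h^\infty),\qquad F=\Big[\frac{1-\theta(t/t_1)}{2\pi it}\Big]^{\wedge},\qquad|F(E)|\le C\langle t_1E\rangle^{-k}.\tag{B8}$$
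Since $b\le Ct_1$, Eq. (B4) gives the first of the bounds
$$\|v\|^2\le Cb\,(1+g/\varepsilon)\langle\eta\rangle^{-k}+O(h^\infty),\qquad\|\psi_0\|^2\le C(1+g/\varepsilon).\tag{B9}$$
In the second, $\psi_0$ is the vector of App. A for $J=J_z$, and we used that $J$ avoids $[-t_1,t_1]$.

### 2. Proof of Lemma 1

We may assume $q\le1$. Take $\ell=r$, and decompose $Pu=\sum_{j\ge0}y_j$ with $y_j=F_j(G)u$. Here $F_0$ is supported in $[0,2]$, and $F_j(E)=F_*(2^{-j}E)$ for $j\ge1$, with $F_*\in C_c^\infty(1/2,2)$. Only $2^j\le C/h$ occurs. By Eq. (B7),
$$\int\|y_j\|^2dz\le Chr\,2^j.$$

For $j\ge1$, write $y_j$ as a time integral and split it with a fixed smooth cutoff at small $|t|$. By Eq. (B2), $Q$ maps the short-time part to $O(h^\infty)$. The remaining multiplier is $O(2^{-jk})$ in Schwartz space. Hence
$$\int\|Qy_j\|^2dz\le Chr\,2^{-jk}.$$

Since $\langle y_j,\mathbb Ay_j\rangle=\|Qy_j\|^2$, Hölder's inequality gives
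$$\int\|\mathbb A^{q/2}y_j\|^2dz\le Chr\,2^{j(1-q)-jkq}.$$
For large $k$ the square roots are summable, so $\int dz\int\lambda^qd\nu_z\le Chr=C\hbar$.

The argument applies equally to the larger shell $r/16\le R\le16r$. Take its indicator as $\omega$ in Eq. (B1). Then $\tilde\omega\ge c$ on $\mathcal S_r$, and the lemma follows. ∎

### 3. Proof of Lemma 2

Set $\varepsilon=\max(r,\hbar/r)^{1/100}$ and $\ell=r/\varepsilon$. Then $\ell\le\varepsilon^{99}$, $h\le\varepsilon^{100}$ and $hr=\hbar\varepsilon$. By Lemma 1 we may assume that $\varepsilon$ is small.

For real $\beta$ and $a=1-e^{-\beta}$, consider
$$\Gamma_z=\int\frac{\lambda\,d\nu_z}{1-a\lambda}=\langle v,(1-aQPQ)^{-1}v\rangle .$$
The inverse has norm at most $e^{|\beta|}$. In Steps 1–3, constants may include a factor $e^{C|\beta|}$. We first show that
$$\int\omega\,\Gamma_z\,dz=\frac\beta a\,2\pi h\int\omega\,\|\psi_0\|^2d\mathcal L+O(hr\,\varepsilon^{-7/8}).\tag{B10}$$

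*Step 1: exceptional packets.* By Eq. (B9) we may discard $|\eta|>h^{-0.01}$. The remaining packets have $|e-\mu|\le Ch^{0.49}$.

Points with $p_F(x)\le\varepsilon$ then have $g\le C\varepsilon$. By Eqs. (B6) and (B9), they contribute $O(hr)$ to both sides of Eq. (B10). At all other points,
$$\big||p|-p_F\big|\le Ch^{0.49},\qquad g=p_F\,[1+O(\varepsilon)],\qquad c\sqrt h\le b\le Ch^{0.49}.$$

Let $\mathcal B=\{|t|\le t_0:\ {\rm dist}(x(t),\partial A)\le h^{0.45}\}$. Liouville's theorem gives
$$\int_{|e-\mu|\le Ch^{0.49}}|\mathcal B|\,dz\le C\ell h^{0.94}.$$
Hence the packets with $|\mathcal B|>h^{1/3}$ fill a volume at most $C\ell h^{0.6}$. Any integrand of size $O(b/\varepsilon)$ contributes $O(hr)$ on this set. We may thus assume $|\mathcal B|\le h^{1/3}$. This takes care of grazing trajectories and corners.

*Step 2: the resolvent.* Use App. A with $\tau=\infty$, and define
$$W\psi=\int\theta(t)\psi(t)e^{itG}u\,dt=\widehat{\theta\psi}(G)u .$$
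Take $\psi=\delta_0+a\psi_\beta$, where $\delta_0$ is the Dirac mass, so that $W\psi=u+aW\psi_\beta$. Then $PW\psi-W\Pi\psi=F_1(G)u$, with
$$F_1(E)=\frac1{2\pi}\int(1_{E\ge0}-1_{E'\ge0})\,\hat\theta(E-E')\,\hat\psi(E')\,dE' .$$
Only opposite signs contribute, and for them $|E-E'|=|E|+|E'|$. By Eq. (A1) and the Hausdorff–Young inequality, $\|\hat\psi_\beta\|_4\le C\|\psi_0\|_{4/3}\le C\varepsilon^{-1/4}$. So $|F_1(E)|\le C\varepsilon^{-1/4}\langle E\rangle^{-k}$, and Eq. (B4) yields
$$\|PW\psi-W\Pi\psi\|\le C\sqrt b\,\varepsilon^{-1/4}.$$

Next, Eq. (A1) gives $\Pi\psi=X_-/[2\pi i(t-i0)]$ and $1_J\Pi\psi=\psi_\beta$. Both are $O(1/\varepsilon)$ on $\mathcal B$. Outside $\mathcal B$ we use Eq. (B2), treating $t=0$ as in Eq. (B8). This gives
$$\|QW\Pi\psi-W\psi_\beta\|+\|QW\psi_\beta-W\psi_\beta\|\le Ch^{1/3}/\varepsilon\le C\sqrt b .$$

Together these estimates say that $(1-aQPQ)W\psi_\beta=v+O(\sqrt b\,\varepsilon^{-1/4})$. At $\beta=0$ they say that $W\psi_0=v+O(\sqrt b\,\varepsilon^{-1/4})$. Since $\|v\|^2\le Cb/\varepsilon$,
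$$\Gamma_z=\langle W\psi_0,W\psi_\beta\rangle+O(b\,\varepsilon^{-3/4}).$$

*Step 3: the scalar product.* We have
$$\langle W\psi_0,W\psi_\beta\rangle=\int ds\,\mathcal C(s)\int dt\,\overline{(\theta\psi_0)(t-s)}\,(\theta\psi_\beta)(t).$$
By Eq. (B3), only $|s|\le h^{0.47}$ matters, and $\int|\mathcal C|\,ds\le Cb$. For such $s$, we have $1_J(t-s)=1_J(t)$ unless $t\in\mathcal B$. Dropping the shift therefore changes the inner integral by $O(h^{1/3}\varepsilon^{-2})$. Removing $\theta$ changes it by $O(1)$.

Let $\psi_0^*$ be the vector built from the point $(x,p_F\,p/|p|)\in\Sigma$. For $|t|\le t_0$ the two trajectories differ by $O(h^{0.49})$, so their sets $J$ differ only within $\mathcal B$. Thus $\|\psi_0\|^2=\|\psi_0^*\|^2+O(1)$. Equations (A2) and (B5) now give
$$\Gamma_z=\frac\beta a\,2\sqrt\pi\,b\,e^{-\eta^2}\|\psi_0^*\|^2+O(b\,\varepsilon^{-3/4}).$$

Both $\Gamma_z$ and the main term are $O(b\,\varepsilon^{-1}\langle\eta\rangle^{-2k})$. Taking a geometric mean, the error is $O(b\,\varepsilon^{-7/8}\langle\eta\rangle^{-k})$, which we integrate by Eq. (B6). For the main term, integration over $|p|$ gives $\int2\sqrt\pi\,b\,e^{-\eta^2}de=2\pi h[1+O(\varepsilon)]$. This proves Eq. (B10).

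In Eq. (B1) we may replace $\tilde\omega$ by $\omega$. Their difference is $O(\sqrt h/\varepsilon)$ on an enlarged shell, where Lemma 1 applies. Elsewhere its integral is $r\,O(h^\infty)$, and $P(x,x)\le C\hbar^{-d}$.

Set $\nu=\hbar^{d-1}\int\omega\,\nu_x\,dx$ and $M=\hbar^{d-1}\int\omega\,m\,dx$. In the original units, Eq. (B10) becomes
$$\mathcal E(\beta)\equiv\int_0^1\frac{\lambda\,d\nu-M\,d\lambda}{1-a\lambda},\qquad|\mathcal E(\beta)|\le Ce^{C|\beta|}\varepsilon^{1/8}\quad(\beta\in\mathbb R).$$

*Step 4: from the resolvent to $f$.* Since $1-a\lambda=1-\lambda+\lambda e^{-\beta}$, the function $\mathcal E$ is analytic for $|{\rm Im}\,\beta|<\pi$. By Lemma 1 it is $O(e^{|{\rm Re}\,\beta|})$ in every smaller strip. Apply the three-lines theorem to $\mathcal E/\cosh^n(\beta/2)$, with $n$ large. It gives
$$|\mathcal E(\beta)|\le Ce^{C|\beta|}\varepsilon^c\qquad\text{for }|{\rm Im}\,\beta|=\pi-2\pi w_0.\tag{B11}$$

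Under $\zeta=1/a$, these two lines form the lens $\zeta=\lambda(w)$, $|{\rm Im}\,w|=w_0$, with vertices at 0 and 1. On it $|f(\zeta)|\le C|\zeta(1-\zeta)|^{2q}$ for some $q\in(0,1)$. Cauchy's formula for $f(\lambda)/\lambda$ gives
$$\int f\,d\nu-\tfrac12U(f)M=\frac1{2\pi i}\oint\frac{f(\zeta)}{\zeta^2}\,\mathcal E\,d\zeta .$$

The lens meets the real axis at a nonzero angle. Lemma 1 therefore gives $|\mathcal E/\zeta|\le C|\zeta|^{-q}|1-\zeta|^{-1}$ on it. The arcs within distance $\varrho$ of the vertices contribute $O(\varrho^q)$. By Eq. (B11), the rest contributes $O(\varrho^{-C}\varepsilon^c)$. Choosing $\varrho$ to be a small power of $\varepsilon$ proves the lemma. ∎

### 4. Proof of Lemma 3

Take $\ell=1$. Label points near $\Sigma$ by their nearest point $z^*\in\Sigma$ and by $\eta$, and keep both fixed as $\hbar\to0$. Let $\psi_0$ and $J$ refer to $z^*$. We claim that, for almost every $z^*$ and every $j\ge0$,
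$$n_z^{-1}\langle v,(QPQ)^jv\rangle\to\frac{\|\psi_0\|^2}{j+1}.\tag{B12}$$

For almost every $z^*$, the times at which the orbit lies on $\partial A$ form a closed null set, by invariance of $\mathcal L$. We may also assume that the orbit has minimal period $\tau$, with $\tau=\infty$ in case (NP).

By the propagation theorem, $\mathcal C(t)=O(\hbar^\infty)$ on compact subsets of $0<|t|<\tau$. With Eq. (B3) this gives
$$n_z^{-1}\int\hat\psi\,d\sigma_z\to\psi(0)\qquad\text{for }\psi\in C_c^\infty(-\tau,\tau).$$
By Eqs. (B4) and (B5), the measures $\sigma_z/n_z$ have uniformly bounded mass on unit intervals. In case (NP) they therefore converge to $dE/2\pi$.

In case (CS), any limit point is carried by $(2\pi/\tau)(\mathbb Z+\frac12)$. Its Fourier transform is then antiperiodic, and equals $\delta_0$ on $(-\tau,\tau)$. So the limit gives mass $1/\tau$ to each lattice point.

In both cases the limit has no atom at 0, and its $L^2$ space is the Fourier image of $\mathcal K$. In case (CS), a function on the line is identified with its antiperiodic sum.

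Let $\mathcal D$ consist of the functions in $C_c^\infty(\mathbb R)$ that vanish near the crossing times. It is dense in $\mathcal K$. The map $W_\hbar\psi=n_z^{-1/2}\hat\psi(G)u$ preserves scalar products on $\mathcal D$ in the limit. Write $y_\hbar\rightsquigarrow\psi$ if
$$\lim_{i\to\infty}\limsup_{\hbar\to0}\|y_\hbar-W_\hbar\psi_i\|=0$$
for a sequence $\psi_i\in\mathcal D$ tending to $\psi$ in $\mathcal K$. Such limits preserve scalar products.

By the convergence of the measures, $n_z^{-1/2}\hat\psi(G)u\rightsquigarrow\psi$ whenever $\hat\psi$ is bounded, rapidly decaying and continuous away from 0. Hence $PW_\hbar\psi\rightsquigarrow\Pi\psi$ on $\mathcal D$. By Eq. (B2), also $QW_\hbar\psi\rightsquigarrow1_J\psi$ on $\mathcal D$. Since $P$ and $Q$ are contractions, $y_\hbar\rightsquigarrow\psi$ implies $Py_\hbar\rightsquigarrow\Pi\psi$ and $Qy_\hbar\rightsquigarrow1_J\psi$.

Equation (B8) now gives $n_z^{-1/2}v\rightsquigarrow\psi_0$, because the antiperiodic sum of $1/t$ is $1/c_\tau(t)$. Equation (B12) follows from Eq. (A2).

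We integrate Eq. (B12) over $(z^*,\eta)$, using Eq. (B5) and dominating by Eq. (B9). With $\nu$ and $M$ defined as above, all moments of $\lambda\,d\nu$ converge to those of $M\,d\lambda$. Near $\lambda=0$ we have $|f|\le C\lambda^{2q}$, so Lemma 1 gives $\int_{\lambda<\varrho}|f|\,d\nu\le C\varrho^q$. Hence $\int f\,d\nu\to U(f)M/2$. ∎

## Appendix C: The vicinity of the boundary

### 1. Proof of Lemma 4

Let $D_\varrho(t)=\mathcal L\{z:R(x)>\varrho,\ t\in J_z\}$, which is even in $t$. For small $t>0$, parametrize the trajectories meeting $\partial A$ by a crossing point and the crossing time $t'\in[0,t]$. Then $d\mathcal L=d\Phi\,dt'$, counted with multiplicity.

The crossings with $|p_\perp|\le\epsilon$ have flux $O(\epsilon)$. In particular, $\ln|p_\perp|$ is integrable. Crossings with $|p_\perp|\le\sqrt t$, or within $Ct$ of an edge of $\partial A$, account for measure $O(t^{3/2})$. Any other crossing is the only one in $[0,t]$, and for it $R(x)=|p_\perp|t'+O(t^2)$. Thus, uniformly in $\varrho\ge0$,
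$$D_\varrho(t)=\int\big(t-\varrho/|p_\perp|\big)_+\,d\Phi+O(t^{3/2}).$$
At $\varrho=0$ this shows that the time integral in Eq. (1) converges.

For $0<s<1$, we have $\int_0^1(t-s)_+t^{-2}dt=-\ln s-1+s$. Dominated convergence, applied to the remainder and to $t>1$, then gives
$$\int_0^\infty\frac{D_\varrho(t)}{t^2}dt=\int\Big(\ln\frac{|p_\perp|}\varrho-1\Big)d\Phi+\int_0^\infty\frac{D(t)-\Phi t\,1_{t<1}}{t^2}dt+o(1).$$
This is the lemma for a sharp cutoff. The cutoff $\chi(R/\varrho)$ is an average of sharp cutoffs at $u\varrho$, in which $\ln u$ has mean zero. ∎

### 2. Proof of Lemma 5

Fix a smooth point $y\in\partial A$, and measure lengths from $y$ in units of $\hbar$. Then $H$ converges to $H_0=-\Delta/2+V(y)$ in the strong resolvent sense, since it converges on the core $C_c^\infty$. The operator $H_0$ has no eigenvalues, so $P$ and $Pe^H$ converge strongly. Also, $Q$ converges strongly to the projector onto the tangent half-space. Hence $f(\mathbb A)$ converges strongly.

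By the Feynman–Kac formula, $e^{-H}(\cdot,x)$ is bounded by a fixed Gaussian and converges in $L^2$. So $P(\cdot,x)=Pe^He^{-H}(\cdot,x)$ is bounded and converges in $L^2$. In the original units this gives $P(x,x)\le C\hbar^{-d}$ everywhere. It also shows that $\hbar^d\rho_f$ converges boundedly to its value for a homogeneous gas and a half-space.

A Fourier transform along the boundary reduces that problem to rescaled copies of $\mathbb A_1$. Neighborhoods of the edges have volume $O(\hbar^2)$ and are negligible. Therefore, at fixed $K$,
$$(2\pi\hbar)^{d-1}\!\int\!\chi(R/K\hbar)\rho_f\,dx\to\frac12\int T_f(K|p_\perp|)\,d\Phi,\qquad T_f(y)=\int\!\chi(|x|/y)\,f(\mathbb A_1)(x,x)\,dx.\tag{C1}$$

To find $T_f$ at large argument, apply Eq. (C1) to the half-line $x>0$ in the 1D harmonic trap with $p_F(0)=1$. Sum Lemma 2 between $K\hbar$ and $K'\hbar$, use Lemma 4, and let $\hbar\to0$. For $K'>K$ this gives
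$$T_f(K')-T_f(K)=\frac{U(f)}{2\pi^2}\ln\frac{K'}K+O(K^{-c}).$$
Hence $2\pi^2T_f(y)=U(f)\ln y+T_0+o(1)$ for some constant $T_0$. Since $T_f(y)=O(y)$ at small $y$,
$$2\pi^2\kappa\int_0^\infty T_f(y)\,y^{-1-\kappa}dy=\frac{U(f)}\kappa+T_0+o(1)\qquad(\kappa\to0).$$

We may exchange the $x$ and $y$ integrals, because $|f|$ is bounded by a positive admissible function $C[\lambda(1-\lambda)]^q$. Moreover, $\kappa\int_0^\infty\chi(|x|/y)\,y^{-1-\kappa}dy=|x|^{-\kappa}[1+O(\kappa^2)]$. Comparison with Eq. (A3) gives $T_0=U(f)\ln2+Y(f)$.

Finally, let $K\to\infty$ in Eq. (C1). Dominated convergence applies because $\ln|p_\perp|$ is integrable. ∎
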